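\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{defin}{Definition}
\numberwithin{equation}{section}

\def\VA{{\rm VA}} \def\Aut{{\rm Aut}} \def\Prod{{\rm Prod}}
\def\R{\mathbb R} \def\F{\mathbb F} \def\Tw{\mathsf T}
\def\DD{\mathcal D} \def\XX{\mathcal X} \def\YY{\mathcal Y}
\def\dv{\operatorname{\mathbf{dim}}}

\title{Word problem and finite subgroups in arbitrary virtual Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the word problem in every virtual Artin group, and in every Artin group, can be solved in quadratic space, and also in exponential time. The same bounds hold for membership in standard parabolic subgroups. We then prove that every finite subgroup of a virtual Artin group is conjugate to a subgroup of its Coxeter group, as conjectured by Gavazzi and Martin. It follows that conjugacy between elements of finite order can be decided within the same bounds.
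\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Throughout, $\Gamma$ is a Coxeter graph with finite vertex set $S$ and Coxeter matrix $(m_{s,t})$. Thus $m_{s,s}=1$, and $m_{s,t}=m_{t,s}\in\{2,3,\dots,\infty\}$ for $s\ne t$, with an edge whenever $m_{s,t}\ge3$. Write $\Prod(a,b,m)$ for the word $aba\cdots$ with $m$ letters. The \emph{Artin group} $A=A[\Gamma]$ has generating set $S$ and one relation $\Prod(s,t,m_{s,t})=\Prod(t,s,m_{s,t})$ for each pair $s\neq t$ with $m_{s,t}<\infty$. Adding the relations $s^2=1$ gives the \emph{Coxeter group} $W=W[\Gamma]$. Bellingeri, Paris and Thiel \cite{BPT23} combined these two groups into a generalization of the virtual braid groups.

\begin{defin}
The \emph{virtual Artin group} $\VA[\Gamma]$ is generated by elements $\sigma_s$, $s\in S$, subject to the relations of $A$, and elements $\tau_s$, $s\in S$, subject to those of $W$, with the further relations
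\[
\sigma_s\,\Prod(\tau_t,\tau_s,m_{s,t}-1)=\Prod(\tau_t,\tau_s,m_{s,t}-1)\,\sigma_r
\qquad(s\ne t,\ m_{s,t}<\infty).
\]
Here $r=s$ for even $m_{s,t}$ and $r=t$ for odd $m_{s,t}$. For $X\subseteq S$, the generators indexed by $X$ generate the \emph{standard parabolic subgroups} $\VA_X[\Gamma]$, $A_X$ and $W_X$.
\end{defin}

The word problem was solved for virtual braid groups in \cite{GP12}, and for virtual Artin groups of spherical or affine type in \cite{BPT23}. G\'alvez Mateos, Gavazzi and Paris \cite[Theorem 1.4]{GGP26} proved that it is solvable in $\VA[\Gamma]$ provided that it is solvable in each $\VA_X[\Gamma]$ such that no label $\infty$ occurs in $X$. A later preprint of OpenAI \cite{OAI26a} proves that the word problem and the parabolic membership problem are decidable in all Artin groups, and states that no complexity bound is asserted. Combined with \cite[Proposition 5.2]{BPT23}, that result already makes the hypothesis in \cite{GGP26} unnecessary. Our main result is unconditional and quantitative.

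\begin{thm}\label{thmA}
Let $\Gamma$ be any Coxeter graph and let $X\subseteq S$. One can decide whether a word of length $n$ represents an element of $\VA_X[\Gamma]$ in deterministic space $O(n^2)$ and, by a second algorithm, in time $2^{O(n)}$. In particular, these bounds hold for the word problem in $\VA[\Gamma]$.
\end{thm}

For Artin groups we can also let the graph vary.

\begin{thm}\label{thmB}
The bounds of Theorem \ref{thmA} hold for membership in $A_X\subseteq A[\Gamma]$. If $\Gamma$ and $X$ are part of the input, with the labels written in binary, then this problem lies in {\rm PSPACE}.
\end{thm}

The word problem asks whether an element is conjugate to the identity. We can replace the identity by any element of finite order. This rests on the next theorem, in which $W$ is identified with the subgroup generated by the $\tau_s$. Gavazzi and Martin \cite{GM26} stated it as the torsion conjecture for virtual Artin groups. They proved it for locally reducible graphs, and noted that it was unknown even for virtual braid groups.

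\begin{thm}\label{thmC}
For any Coxeter graph $\Gamma$, every finite subgroup of $\VA[\Gamma]$ is conjugate to a subgroup of $W$.
\end{thm}

\begin{corl}\label{corD}
Within the bounds of Theorem \ref{thmA}, one can decide whether an element of $\VA[\Gamma]$ has finite order, and whether two elements, one of which has finite order, are conjugate.
\end{corl}

We do not obtain a polynomial time algorithm, nor a solution to the full conjugacy problem.

\begin{rem}
The closest earlier works are \cite{OAI26a,OAI26b}. The following strategy is due to them: add framing vertices to $\Gamma$, let $A$ act on complexes, measure cosets of spherical parabolic subgroups by harmonic extensions of dimension vectors, and recognize $A_X$ as the stabilizer of a framing object. Theorem \ref{detect} is a version of their stabilizer theorem for a different action. We use no result from these preprints, and our argument differs in two ways. First, our action is an explicit recursion on matrices over $\F_2$, which gives the space bound. Second, our central statement, Theorem \ref{stable}, holds for an arbitrary complex and needs no counterpart of their null-layer obstruction. This generality is what yields Theorem \ref{thmC}. For groups of prime power order, that theorem could also be deduced from the $K(\pi,1)$ theorem of \cite{OAI26b} by Smith theory.

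The action is a form of the spherical twists of \cite{KS02,ST01}, which were extended to all Coxeter graphs in \cite{HL24}. Its description by ideals is modelled on \cite{BIRS09}. The reflection functors and convex functions that we use are close to those of \cite{BK12}. The link between extreme cohomological degrees and divisibility goes back to \cite{BT11}.
\end{rem}

Section \ref{sec2} collects preliminaries. In Section \ref{sec3} we construct the action, and in Section \ref{sec4} we prove Theorem \ref{stable}. Theorems \ref{thmA} and \ref{thmB} are proved in Section \ref{sec5}. Theorem \ref{thmC} and Corollary \ref{corD} are proved in Section \ref{sec6}.

\section{Preliminaries}\label{sec2}

\subsection{Coxeter groups}

Our reference is \cite{Bou68}. For $s\ne t$ put $c_{s,t}=2\cos(\pi/m_{s,t})$, which is $2$ if $m_{s,t}=\infty$. Let $V$ be the real vector space with basis $(\alpha_s)_{s\in S}$ and the symmetric form given by $\langle\alpha_s,\alpha_s\rangle=2$ and $\langle\alpha_s,\alpha_t\rangle=-c_{s,t}$. The group $W$ acts faithfully on $V$ by $s(v)=v-\langle v,\alpha_s\rangle\alpha_s$. We write $v=\sum v_s\alpha_s$ and compare vectors coordinatewise. Word length in $W$ is denoted by $\ell$.

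For $X\subseteq S$, let $\Gamma_X$ be the full subgraph on $X$, let $V_X$ be the span of the $\alpha_s$, $s\in X$, and let $\Phi_X=\{w(\alpha_s)\mid w\in W_X,\ s\in X\}$. The set of \emph{roots} is $\Phi=\Phi_S$. A subset $T$ is \emph{spherical} if $W_T$ is finite. Equivalently, $\Phi_T$ is finite, or the form is positive definite on $V_T$. The longest element of $W_T$ is then denoted by $w_T$. A connected graph whose form is positive semidefinite is spherical or affine.

If $\Gamma_K$ is connected, the Perron--Frobenius theorem gives $\nu\in V_K$ with $\nu_s>0$ and $\langle\nu,\alpha_s\rangle=\mu\nu_s$ for all $s\in K$, where $\mu$ is the least eigenvalue of the form on $V_K$. We call $(\nu,\mu)$ a \emph{Perron pair} of $K$.

\begin{lem}\label{max}
Let $T$ be spherical and let $v\in V$.
\begin{itemize}
\item[(1)] If $v_s\ge0$ for $s\notin T$ and $\langle v,\alpha_s\rangle\ge0$ for $s\in T$, then $v\ge0$.
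\item[(2)] Let $U\supseteq T$. If $v\ge0$, $\langle v,\alpha_s\rangle=0$ for $s\in T$, and $\langle v,\alpha_s\rangle>0$ for $s\in U\setminus T$, then $U$ is spherical.
\end{itemize}
\end{lem}

\begin{proof}
(1) Write $v=v^+-v^-$, where $v^\pm\ge0$ have disjoint supports. Then $v^-\in V_T$ and $0\le\langle v,v^-\rangle\le-\langle v^-,v^-\rangle$, so $v^-=0$.

(2) Let $K$ be a component of $\Gamma_U$ not contained in $T$, with Perron pair $(\nu,\mu)$. Then $0<\langle v,\nu\rangle\le\mu\sum_{s\in K}v_s\nu_s$. Hence $\mu>0$ and $K$ is spherical.
\end{proof}

The next lemma is the classical averaging argument of Tits, with a length estimate.

\begin{lem}\label{average}
Let $D$ be a finite subgroup of $W$ and put $L=\sum_{d\in D}\ell(d)$. There are a spherical subset $T$ and $u\in W$ with $\ell(u)\le L$ and $u^{-1}Du\subseteq W_T$.
\end{lem}

\begin{proof}
Let $\eta_0\in V^*$ take the value $1$ on every $\alpha_s$, and put $\eta=\sum_{d\in D}d\eta_0$. If a positive root $\beta$ satisfies $\eta(\beta)\le0$, then some $d^{-1}(\beta)$ is negative. So there are at most $L$ such roots. If $\eta(\alpha_s)<0$, then $s\eta$ is negative on one positive root fewer than $\eta$. Hence some $\eta'=u^{-1}\eta$ with $\ell(u)\le L$ is nonnegative on every $\alpha_s$. The stabilizer of $\eta'$ is $W_T$, where $T=\{s\mid\eta'(\alpha_s)=0\}$ \cite[V.4.6]{Bou68}, and it contains $u^{-1}Du$. Since $\eta'$ vanishes on only finitely many roots, $T$ is spherical.
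\end{proof}

\subsection{Artin groups}

By \cite{vdL83}, we have $A_X\simeq A[\Gamma_X]$ and $A_X\cap A_Y=A_{X\cap Y}$. Both statements pass to infinite graphs by direct limits. Let $A_X^+$ be the submonoid generated by $X$, and put $A^+=A_S^+$. All reduced words for $w\in W$ represent the same element $\dot w\in A^+$.

Let $T$ be spherical and put $\Delta_T=\dot w_T$. On a coset $A_Tg_0$, write $g\preceq g'$ if $g'\in A_T^+g$. By \cite{BS72,Del72}, this is a lattice order, and for $\emptyset\ne U\subseteq T$ the meet of the elements $s^{-1}g$, $s\in U$, is $\Delta_U^{-1}g$.

\begin{lem}\label{meet}
Let $T$ be spherical and let $Q\subseteq A_Tg_0$ satisfy $A_T^+Q\subseteq Q$. Assume that $s^{-1}k,t^{-1}k\in Q$ implies $\Delta_{\{s,t\}}^{-1}k\in Q$, for all $s,t\in T$. Then $Q$ is closed under meets.
\end{lem}

\begin{proof}
Let $g,g'\in Q$. Consider the moves $k\to s^{-1}k$ inside the set $\{k\in Q\mid g\wedge g'\preceq k\}$. They terminate, and by assumption they are locally confluent. By Newman's lemma they are confluent. Both $g$ and $g'$ can be reached from $g\vee g'$, so they have a common descendant, which can only be $g\wedge g'$.
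\end{proof}

\subsection{Virtual Artin groups}

Let $\pi:\VA[\Gamma]\to W$ be the retraction that kills every $\sigma_s$. Define a Coxeter graph $\hat\Gamma$ on $\Phi$ as follows. For $\beta\ne\gamma$, put $\hat m_{\beta,\gamma}=m_{s,t}$ if $(\beta,\gamma)=(w(\alpha_s),w(\alpha_t))$ for some $w,s,t$, and put $\hat m_{\beta,\gamma}=\infty$ otherwise.

\begin{thm}[Bellingeri--Paris--Thiel {\cite[Lemma 2.2, Theorem 2.3]{BPT23}}]\label{bpt}
The element $\delta_\beta=w\sigma_sw^{-1}$ depends only on $\beta=w(\alpha_s)$. The group $\ker\pi$ is the Artin group $A[\hat\Gamma]$, with standard generators $\delta_\beta$.
\end{thm}

Thus $\VA[\Gamma]=A[\hat\Gamma]\rtimes W$, where $W$ permutes the $\delta_\beta$ as it permutes the roots.

\begin{lem}[{\cite[Lemmas 3.5 and 3.7]{GGP26}}]\label{ggp}
We have $\Phi\cap V_X=\Phi_X$. If a pair of elements of $\Phi_X$ has the form $(w(\alpha_s),w(\alpha_t))$, then it has this form with $w\in W_X$ and $s,t\in X$.
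\end{lem}

\begin{lem}\label{short}
There is a constant $C$, depending only on $\Gamma$, with the following property. Let $\beta\ne\gamma$ be images of simple roots under elements of length at most $n$, and assume that $\hat m_{\beta,\gamma}<\infty$. Then $(\beta,\gamma)=(w(\alpha_s),w(\alpha_t))$ for some $s,t\in S$ and some $w$ with $\ell(w)\le C(n+1)$.
\end{lem}

\begin{proof}
Put $m=\hat m_{\beta,\gamma}$. The reflections in $\beta$ and $\gamma$ generate a group $D$ of order $2m$ whose elements have length at most $m(2n+1)$. Take $u$ and $T$ from Lemma \ref{average}. Each of $u^{-1}(\beta)$ and $u^{-1}(\gamma)$ is negated by an element of $W_T$. Since $W_T$ acts trivially on $V/V_T$, both lie in $V_T$. By Lemma \ref{ggp} we can take $w\in uW_T$.
\end{proof}

\subsection{Unfoldings}\label{subunf}

We use a variant of the constructions in \cite{Cri99,Par02}.

\begin{defin}
An \emph{unfolding} of $\Gamma$ is a finite simple graph $\Lambda$ with vertex set $I=\bigsqcup_{s\in S}I_s$ and weights $d_i>0$, such that each $I_s$ is nonempty and contains no edge, and
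\begin{equation}\label{weights}
\sum_{j\in I_t,\ j\sim i}d_j=c_{s,t}\,d_i\qquad(s\ne t,\ i\in I_s).
\end{equation}
Here $\sim$ denotes adjacency. We regard $\Lambda$ as a Coxeter graph whose edges have label $3$.
\end{defin}

Suppose that $m=m_{s,t}<\infty$. The adjacency matrix of each component of $\Lambda_{I_s\cup I_t}$ has a positive eigenvector with eigenvalue $2\cos(\pi/m)$. So this component is of type $A$, $D$ or $E$, with Coxeter number $m$. Writing $\tilde s=\prod_{i\in I_s}i$, it follows that $\Prod(\tilde s,\tilde t,m)=\Prod(\tilde t,\tilde s,m)=\Delta_{I_s\cup I_t}$ (see \cite[V.6 and its exercises]{Bou68}). Hence $s\mapsto\tilde s$ defines a homomorphism $\psi:A\to A[\Lambda]$.

Every $\Gamma$ has an unfolding. For $3\le m<\infty$, let $\Theta_m$ be the path with vertices $1,\dots,m-1$, where $a$ has weight $\sin(a\pi/m)$. Let $\Theta_\infty$ be a triangle with weights $1$. Let $\Theta$ be the product of the vertex sets of the $\Theta_m$, over the distinct labels $m\ge3$ of $\Gamma$. Put $I_s=\{s\}\times\Theta$, with the product weights. Join $(s,\theta)$ to $(t,\theta')$ if $m=m_{s,t}\ge3$, the coordinates $\theta_m$ and $\theta'_m$ are adjacent, and all other coordinates agree. Then \eqref{weights} holds. We call this the \emph{standard unfolding}. The group $\Aut(\Gamma)$ of label-preserving permutations of $S$ acts on it.

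\section{An action of Artin groups on complexes}\label{sec3}

Fix an unfolding $\Lambda$ of $\Gamma$. Form $\Gamma^+$ by attaching to each $s\in S$ a new vertex $s'$, adjacent only to $s$, with label $3$. Form $\Lambda^+$ by attaching to each $i\in I$ a new vertex $i'$ of weight $d_i$. Then $\Lambda^+$ is an unfolding of $\Gamma^+$. From now on $V$ denotes the space associated with $\Gamma^+$. The acting group is still $A=A[\Gamma]$, and spherical subsets are subsets of $S$.

We work over $\F_2$, so there are no signs. Consider the graded quiver on the vertices of $\Lambda^+$ with an arrow $a_{ji}:i\to j$ of degree $0$ whenever $i\sim j$, and a loop $h_i$ of degree $-1$ at each vertex. Let $R$ be its path algebra, with trivial paths $e_i$ and differential
\[
\partial a_{ji}=0,\qquad\partial h_i=\sum_{j\sim i}a_{ij}a_{ji}.
\]
This is the derived preprojective algebra of $\Lambda^+$.

A \emph{complex} will mean a finite-dimensional left differential graded (dg) $R$-module $E$. Put $E_i=e_iE$ and $B_i=\bigoplus_{j\sim i}E_j$. The arrows give chain maps $u_i:E_i\to B_i$ and $v_i:B_i\to E_i$ with $v_iu_i=\partial h_i+h_i\partial$. A \emph{module} is a complex concentrated in degree $0$. We regard each $H^l(E)$ as a module. We write $\simeq$ for the equivalence relation on complexes generated by quasi-isomorphisms.

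For $i\in I$, let $J_i$ be the two-sided dg ideal spanned by all paths other than $e_i$. Put
\[
\Tw_iE=J_i\otimes_RE,\qquad\Tw_i^-E={\rm Hom}_R(J_i,E).
\]
We have $e_jJ_i=e_jR$ for $j\ne i$ and $e_iJ_i=\bigoplus_{j\sim i}a_{ij}R\oplus h_iR$, and similarly on the other side. Hence these functors change only $E_i$ and the maps $u_i,v_i,h_i$. Marking the new maps with a prime, we find $(\Tw_iE)_i^k=B_i^k\oplus E_i^{k+1}$ and
\begin{equation}\label{plus}
\begin{gathered}
\partial'(b,e)=(\partial b+u_ie,\partial e),\qquad v_i'(b)=(b,0),\\
u_i'=u_ip,\qquad h_i'=(0,p),\qquad\text{where }p(b,e)=v_ib+h_ie.
\end{gathered}
\end{equation}
Likewise $(\Tw_i^-E)_i^k=B_i^k\oplus E_i^{k-1}$ and
\begin{equation}\label{minus}
\begin{gathered}
\partial'(b,e)=(\partial b,v_ib+\partial e),\qquad u_i'(b,e)=b,\\
v_i'=qv_i,\qquad h_i'(b,e)=q(e),\qquad\text{where }q(e)=(u_ie,h_ie).
\end{gathered}
\end{equation}
The inclusion $J_i\subseteq R$ induces morphisms $\Tw_iE\to E\to\Tw_i^-E$. They are $p$ and $q$ at the vertex $i$, and the identity elsewhere.

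\begin{prop}\label{action}
The assignments $i\mapsto\Tw_i$ and $i^{-1}\mapsto\Tw_i^-$ define an action of $A[\Lambda]$ on complexes up to $\simeq$.
\end{prop}

\begin{proof}
The new spaces are mapping cones, up to shift, so both functors preserve quasi-isomorphisms. The unit $E\to\Tw_i^-\Tw_iE$ and the counit $\Tw_i\Tw_i^-E\to E$ of the adjunction are the identity away from $i$. At $i$ they are $e\mapsto(u_ie,(0,e))$ and $(b,(b',e))\mapsto v_ib+e$. The first is injective and the second is surjective. Their cokernel and kernel, respectively, are cones of the identity of $B_i$, up to shift. So both maps are quasi-isomorphisms.

If $i\not\sim j$, the formulas show that $\Tw_i$ and $\Tw_j$ commute. Let $i\sim j$. A right ideal spanned by paths is the direct sum of the right ideals generated by its minimal paths. So it is projective as a graded module, and in particular $J_i\otimes_RJ_j\otimes_RJ_i=J_iJ_jJ_i$. A path lies in this product if and only if it factors as $p_1p_2p_3$ with $p_1,p_3\ne e_i$ and $p_2\ne e_j$. The paths that do not are
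\[
e_i,\quad e_j,\quad a_{ij},\quad a_{ji},\quad h_i,\quad a_{ij}a_{ji}.
\]
Put $J=J_iJ_jJ_i+J_jJ_iJ_j$. The quotient $J/J_iJ_jJ_i$ has basis $h_i$, $a_{ij}a_{ji}$, and it is acyclic.

The cone of the inclusion $J_iJ_jJ_i\to J$ is therefore an acyclic right dg module. As a graded module it is a finite sum of shifts of modules $e_kR$. Since $R$ lies in degrees $\le0$, the differential of a generator involves only generators of higher degree. So the cone is semi-free and acyclic, hence contractible. It follows that $\Tw_i\Tw_j\Tw_iE\to J\otimes_RE$ is a quasi-isomorphism. By symmetry, $\Tw_i\Tw_j\Tw_iE\simeq\Tw_j\Tw_i\Tw_jE$.
\end{proof}

Through $\psi$, the group $A$ acts as well, and we write $gE$ for the result. An element of $A_X$ does not change the cohomology at vertices outside $I_X=\bigcup_{s\in X}I_s$.

Say that $E$ is \emph{bounded by $l$} if $H^k(E)=0$ for all $k>l$. For a module $M$, put $\Sigma_iM=H^0(\Tw_iM)$. This functor replaces $M_i$ by $\operatorname{coker}u_i$, so it is right exact. Suppose that $E$ is bounded by $l$. The long exact sequences of the cones give the following.
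\begin{itemize}
\item[(a)] $\Tw_iE$ is bounded by $l$, and $H^l(\Tw_iE)=\Sigma_iH^l(E)$.
\item[(b)] $\Tw_i^-E$ is bounded by $l$ if and only if $v_i:H^l(B_i)\to H^l(E_i)$ is onto.
\end{itemize}
Put
\[
P_l=P_l(E)=\{g\in A\mid gE\text{ is bounded by }l\}.
\]
By (a), we have $A^+P_l\subseteq P_l$.

\begin{lem}\label{Pmeet}
If $T$ is spherical, then $P_l\cap A_Tg$ is closed under meets.
\end{lem}

\begin{proof}
Let $E$ be any complex such that $\Tw_i^-E$ and $\Tw_j^-E$ are bounded by $l$, where $i\ne j$. Then so is $E$. The morphism $E\to\Tw_i^-E$ is the identity at $j$, so the surjectivity in (b) at $j$ passes from $E$ to $\Tw_i^-E$. Hence $\Tw_j^-\Tw_i^-E$ is bounded by $l$, and by symmetry so is $\Tw_i^-\Tw_j^-E$. If $i\sim j$, then $\Tw_i^-\Tw_j^-\Tw_i^-E\simeq\Tw_j^-\Tw_i^-\Tw_j^-E$. The first expression shows that this complex is bounded by $l$ away from $i$, and the second that it is bounded by $l$ away from $j$. In all cases, $\Delta_{\{i,j\}}^{-1}E$ is bounded by $l$.

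Thus Lemma \ref{meet} applies to spherical subsets of $\Lambda$. Now let $s,t\in T$ be distinct, with $s^{-1}k,t^{-1}k\in P_l$. By (a), $\Tw_i^-(kE)$ is bounded by $l$ for every $i\in I_s\cup I_t$. Hence so is $\Delta_{I_s\cup I_t}^{-1}(kE)=\Delta_{\{s,t\}}^{-1}kE$. A second application of Lemma \ref{meet} concludes.
\end{proof}

For a module $M$, let $\dv M\in V$ be the vector whose coordinate at a vertex $s$ of $\Gamma^+$ is $\sum_{i\in I_s}d_i\dim M_i$. For $s\in S$ put $\Sigma_s=\prod_{i\in I_s}\Sigma_i$. By \eqref{weights},
\begin{equation}\label{reflect}
\dv\Sigma_sM=s(\dv M)+\Big(\sum_{i\in I_s}d_i\dim\ker u_i\Big)\alpha_s.
\end{equation}
Similarly, $\chi(E)=\sum_k(-1)^k\dv H^k(E)$ satisfies $\chi(sE)=s(\chi(E))$. Put
\[
x(g)=x_l(g)=\dv H^l(gE).
\]

\begin{prop}\label{props}
Let $g\in P_l$ and $s\in S$.
\begin{itemize}
\item[(1)] $x(sg)-s(x(g))\in\R_{\ge0}\alpha_s$.
\item[(2)] $x(bssg)\ge x(bsg)$ for all $b\in A^+$.
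\item[(3)] Let $T$ be spherical. There are nonnegative vectors $p_0=x(g),p_1,\dots,p_n$ such that each $p_{j-1}-p_j$ is a positive multiple of some $\alpha_t$ with $t\in T$, and
\[
x(\dot wg)\ge w(p_j)\quad(w\in W_T,\ 0\le j\le n),\qquad x(\Delta_Tg)=w_T(p_n).
\]
\end{itemize}
\end{prop}

\begin{proof}
Put $M=H^l(gE)$. Part (1) follows from (a) and \eqref{reflect}. In $\Sigma_sM$ the maps $v_i$, $i\in I_s$, are onto. So the natural morphism $\Sigma_s\Sigma_sM\to\Sigma_sM$ is onto, and right exactness gives (2).

For (3), note that a nonzero vector in $\ker u_i$ spans a one-dimensional submodule. Factor out such submodules, with $i\in I_T$, for as long as possible. This gives successive quotients $M=M_0,M_1,\dots,M_n=N$, where $u_i$ is injective on $N$ for all $i\in I_T$. Put $p_j=\dv M_j$.

For any module $M'$ we have $\dv H^0(\dot wM')\ge w(\dv M')$. This follows from \eqref{reflect} by induction on $\ell(w)$, because $w(\alpha_s)\ge0$ when $\ell(ws)>\ell(w)$. By right exactness, $x(\dot wg)\ge\dv H^0(\dot wM_j)\ge w(p_j)$.

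For each $i\in I_T$, the element $\psi(\Delta_T)$ has a positive expression ending with $i$, and $\Sigma_i$ kills the one-dimensional module at $i$. By right exactness again, $H^0(\Delta_TM)\cong H^0(\Delta_TN)$.

Finally, consider vector space duality $E\mapsto E^*$, with degrees reversed and $a_{ij}$ acting as the transpose of $a_{ji}$. It exchanges \eqref{plus} and \eqref{minus}. For $t\in T$, the cohomology of $tN$ lies in degree $0$, so $t^{-1}N^*$ is bounded by $0$. By Lemma \ref{Pmeet}, so is $\Delta_T^{-1}N^*\simeq(\Delta_TN)^*$. Hence the cohomology of $\Delta_TN$ lies in degree $0$, and $x(\Delta_Tg)=\chi(\Delta_TN)=w_T(p_n)$.
\end{proof}

\section{Cosets of spherical parabolic subgroups}\label{sec4}

Fix a complex $E$ and an integer $l$. A \emph{cell of type $T$} is a coset $A_Tg$ with $T$ spherical. Let $\DD$ be the graph whose vertices are the cells, with an edge between $A_{T\setminus\{r\}}g$ and $A_Tg$ for each $r\in T$. It is connected, since $S$ generates $A$. Let $\DD_l$ be the full subgraph on the cells that meet $P_l$.

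Let $\kappa\in\DD_l$ have type $T$. The coordinates of $x(g)$ outside $T$ are the same for all $g\in\kappa$. Let $z(\kappa)=z_l(\kappa)$ be the unique vector that has these coordinates outside $T$ and is orthogonal to $V_T$. This is the harmonic extension of \cite{OAI26b}. By Lemma \ref{max}\,(1), $z(\kappa)\ge0$.

\begin{defin}
A cell $\kappa\in\DD_l$ is \emph{stable} if $\langle z(\kappa),\alpha_s\rangle\le0$ for all $s\in S$, and $x(g)\ge z(\kappa)$ for all $g\in\kappa\cap P_l$.
\end{defin}

\begin{thm}\label{stable}
Assume that $P_l\ne\emptyset$. The stable cells span a nonempty connected subgraph of $\DD_l$, on which $z$ takes a constant value $z_*$. They are all contained in one coset $A_Yg$, where $Y=\{s\in S\mid\langle z_*,\alpha_s\rangle=0\}$. If $z_*=0$, then $P_{l-1}\ne\emptyset$.
\end{thm}

We first study a single cell $\kappa\in\DD_l$, of type $T$. Put $Q=\kappa\cap P_l$, $z=z(\kappa)$, and $y(g)=x(g)-z\in V_T$ for $g\in Q$. Since $W_T$ fixes $z$, Proposition \ref{props}\,(1) gives
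\begin{equation}\label{yrefl}
y(sg)-s(y(g))\in\R_{\ge0}\alpha_s\qquad(g\in Q,\ s\in T).
\end{equation}
Let $(\varpi_r)_{r\in T}$ be the basis of $V_T$ dual to $(\alpha_r)_{r\in T}$.

The \emph{facets} of $\kappa$ are the cells $[g,r]=A_{T\setminus\{r\}}g$, with $g\in Q$ and $r\in T$. The \emph{value} of $[g,r]$ is $y(g)_r=\langle\varpi_r,y(g)\rangle$. It depends only on the facet. A facet is \emph{low} if its value is $\le0$. Two facets are \emph{linked} if they share an element of $Q$. Two low facets are \emph{joined} if they are the ends of a sequence of low facets in which consecutive terms are linked.

\begin{prop}\label{facets}
If some facet of $\kappa$ has negative value, then any two low facets are joined.
\end{prop}

\begin{proof}
\emph{Step 1: reductions.}
Let $[g,r]$ and $[g',t]$ be facets, let $K$ be the component of $r$ in $\Gamma_T$, and suppose that $t\notin K$. Write $g'=a_1a_2g$ with $a_1\in A_K$ and $a_2\in A_{T\setminus K}$. The element $k=a_2g=a_1^{-1}g'$ lies in both facets. The cohomology of $kE$ is that of $gE$ on $I_K$ and that of $g'E$ elsewhere, so $k\in Q$. Thus these facets are linked. We may therefore assume that there is one component $K$ of $\Gamma_T$ such that $r\in K$ for every low facet $[g,r]$.

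Suppose that $K=\{r\}$. By Lemma \ref{Pmeet}, two distinct low facets can be written $[r^nk,r]$ and $[r^{n'}k,r]$, with $k\in Q$ and $0\le n<n'$. By Proposition \ref{props}\,(2) and \eqref{yrefl},
\[
y(r^{n'}k)_r\ge y(r^{n+1}k)_r\ge-y(r^nk)_r.
\]
So both values are zero. A facet of negative value is then the only low facet. From now on we assume that $|K|\ge2$.

\emph{Step 2: a convex function.}
For $k\in Q$, define a convex, positively homogeneous function on $V_T$ by
\[
f_k(\xi)=\max_{w\in W_T}\langle w(\xi),y_w\rangle,\qquad\text{where }y_w=y(\dot wk).
\]
By \eqref{yrefl}, we have $y_{sw}=s(y_w)+\varepsilon\alpha_s$ with $\varepsilon\ge0$. This holds whichever of $w$ and $sw$ is longer, because the equation is symmetric in them. Hence
\[
\langle sw(\xi),y_{sw}\rangle=\langle w(\xi),y_w\rangle-\varepsilon\langle w(\xi),\alpha_s\rangle.
\]
So replacing $w$ by $sw$ does not decrease this quantity if $\langle w(\xi),\alpha_s\rangle\le0$. Such moves lead from any $w$ to any $w'$ for which $w'(\xi)$ lies in the closed fundamental chamber $\sum\R_{\ge0}\varpi_r$. The maximum is therefore attained at every such $w'$. In particular, $f_k$ is linear on each closed chamber.

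Call the vectors $\xi=w^{-1}(\varpi_r)$ \emph{weights}. A weight determines $r$ and the coset $W_{T\setminus\{r\}}w$, so it determines the facet $\phi_k(\xi)=[\dot wk,r]$. The value of this facet is $f_k(\xi)$. Weights in a common closed chamber give linked facets.

\emph{Step 3: if $\phi_k(\xi)$ and $\phi_k(\xi')$ are low, and $\xi,\xi'$ are not on opposite rays, then these facets are joined.}
The segment $[\xi,\xi']$ avoids $0$, and $f_k\le0$ on it. Subdivide it into pieces that each lie in a closed chamber. Each subdivision point is a positive combination of the weights of the open face containing it, so $f_k\le0$ at one of these weights. Choose one for each point. Consecutive choices lie in a common closed chamber, which proves the claim.

Note that in the excluded case of opposite rays, convexity forces $f_k(\xi)=f_k(\xi')=0$.

\emph{Step 4: if $s\in T$, and $\phi_k(\xi)$ and $\phi_k(s(\xi))$ are low, then they are joined.}
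By Step 3 we may assume that $\xi$ is proportional to $\alpha_s$ and that $f_k(\pm\alpha_s)=0$. In particular $s\in K$. Apply Proposition \ref{props}\,(3) to $k$. It gives $f_k(\zeta)\ge\langle\zeta,p_j-z\rangle$ for all $\zeta\in V_T$ and all $j$. Hence every $p_j-z$ is orthogonal to $\alpha_s$, and no $p_{j-1}-p_j$ is a multiple of $\alpha_s$. It follows that
\[
f_k(\varpi_s)+f_k(-\varpi_s)=\langle\varpi_s,p_0-z\rangle-\langle\varpi_s,p_n-z\rangle=0.
\]
Here the two terms are computed with $w=1$ and $w=w_T$. So one of the weights $\pm\varpi_s$ gives a low facet. This weight is not proportional to $\alpha_s$, because $s$ has a neighbour in $K$. Now apply Step 3 twice.

\emph{Step 5: if $k\in Q$, $b\in A_T^+$, and $[bk,r]$ is low, then it is joined to a facet $\phi_k(\xi)$ of no greater value.}
We use induction on the length of $b$. There is nothing to prove if $b$ is represented by a reduced word of $W_T$. Otherwise, by considering a longest reduced prefix, we can write $b=\dot wssb'$ with $\ell(ws)>\ell(w)$ and $b'\in A_T^+$. Put $k'=sb'k$ and $\xi=w^{-1}(\varpi_r)$. Then
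\[
[bk,r]=\phi_{k'}(s(\xi)),\qquad[\dot wsb'k,r]=\phi_{k'}(\xi).
\]
By Proposition \ref{props}\,(2), the value of the second facet is at most that of the first. By Step 4 they are joined, and the induction hypothesis applies to $\dot wsb'$.

To conclude, take a facet of negative value and any low facet. By Lemma \ref{Pmeet}, they have representatives with a common lower bound $k\in Q$. By Step 5 they are joined to facets $\phi_k(\xi)$ and $\phi_k(\xi')$ with $f_k(\xi)<0$ and $f_k(\xi')\le0$. These two weights cannot be on opposite rays, so Step 3 applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
\emph{Step 1: orienting $\DD_l$.}
Each edge of $\DD_l$ connects a cell $\kappa$, of type $T$, to one of its facets $\kappa'=[g,r]$. We have
\[
z(\kappa')-z(\kappa)=\langle z(\kappa'),\alpha_r\rangle\,\varpi_r.
\]
By Lemma \ref{max}\,(1), $\varpi_r\ge0$, and its $r$-coordinate is $\langle\varpi_r,\varpi_r\rangle>0$. So the value of $\kappa'$ has the sign of $\langle z(\kappa'),\alpha_r\rangle$. Orient the edge $\kappa\to\kappa'$ if $\kappa'$ is low, and $\kappa'\to\kappa$ otherwise.

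The \emph{height} of a cell $\kappa$ of type $T$ is the pair $(\sum_sz(\kappa)_s,|T|)$, ordered lexicographically. It strictly decreases along arrows. For fixed $T$, the first entry is a linear form with nonnegative coefficients in the integers $\dim H^l(gE)_i$. So it takes finitely many values below any bound, and the set of heights is well ordered.

By Lemma \ref{max}\,(2), there is an arrow from $\kappa$ to the cell of type $T\cup\{s\}$ containing it exactly when $\langle z(\kappa),\alpha_s\rangle>0$. Thus $\kappa$ is stable if and only if every arrow leaving it goes to a facet of value zero. Such a facet has the same vector $z$, and it is again stable by definition. In particular, adjacent stable cells have the same vector $z$.

\emph{Step 2: if $\kappa$ is not stable, and $\kappa\to\kappa_1$ and $\kappa\to\kappa_2$ are distinct arrows, then $\kappa_1$ and $\kappa_2$ are connected in $\DD_l$ through cells of smaller height than $\kappa$.}
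Let $T$ be the type of $\kappa$.

Suppose first that $\kappa_1$ and $\kappa_2$ have types $T\cup\{s\}$ and $T\cup\{t\}$. By Lemma \ref{max}\,(2), there is a cell $\kappa_3\supseteq\kappa$ of type $T\cup\{s,t\}$. It is adjacent to both. By Lemma \ref{max}\,(1), $z(\kappa)-z(\kappa_3)\ge0$. This vector is nonzero, since it pairs positively with $\alpha_s$.

Suppose next that $\kappa_1$ has type $T\cup\{s\}$ and that $\kappa_2=[g,r]$. Put $U=(T\cup\{s\})\setminus\{r\}$ and $\kappa_3=A_Ug$. This cell is adjacent to both. The vector $z(\kappa)-z(\kappa_3)$ is nonnegative outside $U$, because $\kappa_2$ is low. It pairs nonnegatively with $\alpha_t$ for $t\in U$, and positively with $\alpha_s$. So it is again nonnegative and nonzero.

Suppose finally that both are facets. If some arrow goes from $\kappa$ to a larger cell, apply the previous case twice. Otherwise some facet has negative value. By Proposition \ref{facets}, we may then assume that $\kappa_1=[g,r]$ and $\kappa_2=[g,t]$ with $g\in P_l$. The cell $\kappa_3=A_{T\setminus\{r,t\}}g$ is adjacent to both. Its type is smaller than $T$, and $z(\kappa_3)\le z(\kappa)$ by Lemma \ref{max}\,(1).

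\emph{Step 3: in each component of $\DD_l$, the stable cells span a nonempty connected subgraph.}
From every cell, some directed path leads to a stable cell. We show by induction on the height that all stable cells reachable from $\kappa$ lie in one component $c(\kappa)$ of the subgraph of stable cells. For stable $\kappa$ this follows from Step 1. Let $\kappa$ be unstable. By induction, $c$ is defined on the cells of smaller height, and it agrees at the two ends of any edge between such cells. By Step 2, $c$ takes the same value at the ends of all arrows leaving $\kappa$. This completes the induction. The function $c$ is then constant along every edge, which proves the claim.

\emph{Step 4: $\DD_l$ is connected.}
We claim that, for every $k$, the cells of $\DD_{k-1}$ are exactly the cells of $\DD_k$ with $z_k=0$. One inclusion is clear. Conversely, let $g\in P_k$ and $z_k(A_Tg)=0$. Then $x_k(g)\in V_T$, so the vector $p_n$ in Proposition \ref{props}\,(3) is a nonnegative element of $V_T$. Hence $0\le x_k(\Delta_Tg)=w_T(p_n)\le0$, and $\Delta_Tg\in P_{k-1}$. This proves the claim, and also the last assertion of the theorem.

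Cells with $z_k=0$ are stable in $\DD_k$. By Steps 1 and 3, two cells of $\DD_{k-1}$ that are connected in $\DD_k$ are therefore connected in $\DD_{k-1}$. Any two cells of $\DD_l$ are connected in $\DD$, hence in $\DD_k$ for some large $k$. By descending induction they are connected in $\DD_l$.

This proves the first assertion. Each stable cell has type contained in $Y$, and adjacent cells intersect. So all stable cells lie in one coset of $A_Y$.
\end{proof}

\section{Word problem}\label{sec5}

For $X\subseteq S$, let $F_X$ be the module with $\F_2$ at each vertex $i'$, $i\in I\setminus I_X$, and with $0$ elsewhere. The following criterion should be compared with the stabilizer theorem of \cite{OAI26a}.

\begin{thm}\label{detect}
Let $\Lambda$ be any unfolding of $\Gamma$ and let $g\in A$. Then $g\in A_X$ if and only if $(gF_X)_i$ is acyclic for every $i\in I$. In particular, $\psi:A\to A[\Lambda]$ is injective.
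\end{thm}

\begin{proof}
For $i\in I_X$, the module $F_X$ vanishes at $i$ and at its neighbours. So $A_X$ fixes $F_X$, which gives one implication.

Conversely, assume acyclicity, and apply Theorem \ref{stable} with $E=F_X$ and $l=0$. The elements $1$ and $g$ lie in $P_0$, and $x(1)=x(g)=\dv F_X$. The pairing of this vector with $\alpha_s$ is zero for $s\in X$ and negative for $s\in S\setminus X$. So the cells $\{1\}$ and $\{g\}$ are stable, and $Y=X$. Hence $g\in A_X$.

If $\psi(g)=1$, then $gF_\emptyset\simeq F_\emptyset$, so $g\in A_\emptyset=\{1\}$.
\end{proof}

\begin{prop}\label{algo}
Suppose given $\Gamma$ with $S\neq\emptyset$, a subset $X$, and a word of length $n$ over $S^{\pm1}$. Put $N=3^n|S||\Theta|$, with $\Theta$ as in Subsection \ref{subunf}. One can decide whether the word represents an element of $A_X$ in time $N^{O(1)}$, and also in space $O(\log^2N)$. The implied constants are absolute.
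\end{prop}

\begin{proof}
Use the standard unfolding. Encode a complex by the graph $\Lambda^+$ and the matrices of $\partial$, $a_{ij}$ and $h_i$ over $\F_2$, forgetting degrees. Start with $F_X$ and read the word from right to left. For a letter $s^{\pm1}$, apply \eqref{plus} or \eqref{minus} at all vertices of $I_s$ simultaneously. Every vertex has at most two neighbours in $I_s$, so one step multiplies the total dimension by at most $3$. All dimensions are therefore at most $N$. By Theorem \ref{detect}, it remains to check that $2\operatorname{rank}(\partial|_{E_i})=\dim E_i$ for each $i\in I$ in the final complex $E$. With Gaussian elimination, all this takes time $N^{O(1)}$.

For the space bound we do not store the matrices. In one step, each block of a new matrix is zero, an identity matrix, an old block, or a product of two old blocks. So any bit of the new encoding can be computed in space $O(\log N)$ from queries to the old one. The initial encoding is also computable in space $O(\log N)$. Answering each query by a recursive call, we obtain any bit of the final encoding in space $O((n+1)\log N)=O(\log^2N)$. Finally, rank over $\F_2$ lies in uniform ${\rm NC}^2$ \cite{Mul87}. So it can be computed for $N\times N$ matrices in space $O(\log^2N)$ \cite{Bor77}.
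\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Apply Proposition \ref{algo}. For fixed $\Gamma$ we have $\log N=O(n)$. In general, $|\Theta|$ is at most three times the product of the finite labels, so $\log N$ is linear in the size of the input.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
The numbers $c_{s,t}$ are algebraic integers, so they generate a ring of finite rank over $\mathbb Z$. The matrix of a word of length $O(n)$ in $W$ has entries in this ring and takes $O(n)$ bits. Hence we can run through all such words, and compare the resulting matrices or roots exactly, in space $O(n)$ and time $2^{O(n)}$.

Let $g$ be represented by a word of length $n$. Moving the letters $\tau_s$ to the right gives
\[
g=kw,\qquad k=\delta_{\beta_1}^{\varepsilon_1}\cdots\delta_{\beta_m}^{\varepsilon_m},\qquad m\le n,\quad\ell(w)\le n,
\]
where $\varepsilon_j=\pm1$ and each $\beta_j$ is the image of a simple root under an element of length at most $n$. Put $\XX=\{\beta_1,\dots,\beta_m\}$ and $\YY=\XX\cap\Phi_X$. By Lemma \ref{ggp}, $\YY$ can be read off from the coordinates of the roots. By Lemma \ref{short}, exhaustive search determines the Coxeter matrix of $\hat\Gamma_\XX$. This matrix takes $O(n^2)$ bits.

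The group $\VA_X[\Gamma]$ is the semidirect product of $\langle\delta_\beta\mid\beta\in\Phi_X\rangle$ and $W_X$. By Theorem \ref{bpt} and \cite{vdL83}, we have $g\in\VA_X[\Gamma]$ if and only if $w\in W_X$ and $k$ lies in the subgroup $A[\hat\Gamma_\YY]$ of $A[\hat\Gamma_\XX]$. The first condition is tested by searching through the words of length at most $n$ over $X$. The second is tested by Proposition \ref{algo}. The finite labels of $\hat\Gamma_\XX$ are labels of $\Gamma$, so $|\Theta|$ is bounded in terms of $\Gamma$. As $|\XX|\le n$, we have $\log N=O(n)$.
\end{proof}

\section{Finite subgroups}\label{sec6}

A \emph{symmetry} of $A$ is a permutation of the set $A$ of the form $\gamma(g)=\varphi(g)a$, with $\varphi\in\Aut(\Gamma)$ and $a\in A$. Symmetries form a group. They send cells to cells and preserve the orders $\preceq$. If a finite group of symmetries preserves a cell, then it fixes an element of that cell, namely the meet of an orbit.

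\begin{thm}\label{fixed}
Every finite group $G$ of symmetries of $A$ fixes an element of $A$.
\end{thm}

\begin{proof}
We argue by induction on $|S|$. If $S$ is spherical, then $A$ is a cell and we are done.

\emph{Case 1: $\Gamma$ is disconnected.}
The set $A$ is the product of the $A_K$, where $K$ runs over the components, and $G$ permutes the factors. Choose one component $K$ in each $G$-orbit. Its stabilizer acts on $A_K$ by symmetries, so it has a fixed point by induction. Transporting these points to the other factors gives a fixed point of $G$.

\emph{Case 2: $\Gamma$ is connected, and neither spherical nor affine.}
Use the standard unfolding. Each $\varphi\in\Aut(\Gamma)$ acts on complexes by relabelling the vertices. Denoting this action by $\varphi_*$, we have $\varphi_*F_\emptyset=F_\emptyset$ and $\varphi_*(gE)\simeq\varphi(g)\varphi_*E$. Choose a $G$-orbit $\Omega\subseteq A$ and put
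\[
E=\bigoplus_{a\in\Omega}a^{-1}F_\emptyset.
\]
Let $\gamma\in G$ have graph automorphism $\varphi$. Since $\gamma(g)\gamma(a)^{-1}=\varphi(ga^{-1})$, we have $\gamma(g)E\simeq\varphi_*(gE)$. So $G$ preserves every $P_l$, and $x(\gamma(g))=\varphi(x(g))$. Hence $G$ permutes the stable cells of $\DD_l$.

The set $P_l$ is nonempty for large $l$. It is empty for $l<0$, because of the vertices $i'$. Apply Theorem \ref{stable} to the least $l$ with $P_l\ne\emptyset$. Then $z_*\ne0$, and $G$ preserves $Y$ and the coset $A_Yg$ containing the stable cells.

Suppose that $Y=S$, and let $(\nu,\mu)$ be a Perron pair of $S$. The equation $\langle z_*,\nu\rangle=0$ reads
\[
\mu\sum_{s\in S}\nu_s(z_*)_s=\sum_{s\in S}\nu_s(z_*)_{s'}.
\]
Since $z_*$ is nonnegative and nonzero, we get $\mu\ge0$. This contradicts the assumption on $\Gamma$. So $Y\ne S$. Right translation identifies $A_Yg$ with $A[\Gamma_Y]$, on which $G$ then acts by symmetries, and the induction hypothesis applies.

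\emph{Case 3: $\Gamma$ is connected and affine.}
The order complex of the poset of cells is the Deligne complex. It is finite-dimensional. It is contractible by the $K(\pi,1)$ theorem for affine Artin groups \cite{PS21}, together with \cite[Section 1.5]{CD95}. By Smith theory \cite[VII.10]{Bro82}, the fixed subcomplex of a finite $p$-group of symmetries is $\F_p$-acyclic, hence nonempty and connected. In particular, such a group preserves a cell and fixes an element of $A$. Nontrivial right translations have no fixed point, so $G$ embeds in $\Aut(\Gamma)$. We may also assume that $|G|$ is not a prime power.

The only connected affine graphs whose automorphism group is not a $2$-group are among $\tilde A_n$ ($n\ge2$), $\tilde D_4$ and $\tilde E_6$. Their automorphism groups are, respectively, a dihedral group, $\mathfrak S_4$ and $\mathfrak S_3$. So $G$ has a nontrivial normal $p$-subgroup $G_0$, which in type $\tilde A_n$ we take to consist of rotations. After conjugating by a translation, we may assume that $G_0$ fixes $1$, that is, $G_0\subseteq\Aut(\Gamma)$. Its fixed set is then a subgroup $A^{G_0}$ of $A$, and this set is preserved by $G$.

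We claim that $A^{G_0}$ is generated by the elements $\Delta_O$, where $O$ runs over the spherical $G_0$-orbits in $S$. The corresponding statement for $A_T$, with $T$ spherical and $G_0$-invariant, is well known (see \cite{Cri00}). Indeed, a fixed positive element divisible by $s$ is divisible by $\Delta_{G_0s}$, and every element becomes positive after multiplication by a power of $\Delta_T$. Now let $g\in A^{G_0}$. The fixed subcomplex is connected, so $\{1\}$ and $\{g\}$ are the ends of a sequence of $G_0$-invariant cells in which consecutive terms are nested. Choose a fixed element in each cell. Two consecutive choices differ by an element of some $A_T^{G_0}$, which proves the claim.

If $G_0$ is transitive on $S$, then $A^{G_0}=\{1\}$ and $G$ fixes $1$. Otherwise no $G_0$-orbit contains an edge. This is clear for rotations of a cycle, and the automorphisms of $\tilde D_4$ and $\tilde E_6$ preserve the distance to the central vertex.

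For orbits $O\ne O'$, let $n_{O,O'}$ be the number of neighbours in $O'$ of a vertex of $O$. Give the vertices of $O$ the weight $|O|^{-1/2}$. Since $|O|\,n_{O,O'}=|O'|\,n_{O',O}$, equation \eqref{weights} holds with the constant $(n_{O,O'}n_{O',O})^{1/2}$. This constant is an adjacency eigenvalue of a subgraph of $\Gamma$, so it is at most $2$. It therefore equals $2\cos(\pi/\bar m_{O,O'})$ for some $\bar m_{O,O'}\in\{2,3,4,6,\infty\}$. Thus $\Gamma$ is an unfolding of a Coxeter graph $\bar\Gamma$ on $S/G_0$.

By Theorem \ref{detect} and the claim, $\psi:A[\bar\Gamma]\to A$ is an isomorphism onto $A^{G_0}$. Since $G$ normalizes $G_0$, it permutes the orbits, and it acts on $A[\bar\Gamma]$ by symmetries. As $|S/G_0|<|S|$, the induction hypothesis applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Let $G$ be a finite subgroup of $\VA[\Gamma]=A[\hat\Gamma]\rtimes W$. Write each $\gamma\in G$ as $k_\gamma w_\gamma$. Choose a finite $\pi(G)$-invariant set $\XX\subseteq\Phi$ such that every $k_\gamma$ lies in $A[\hat\Gamma_\XX]$. Identify $g\in A[\hat\Gamma]$ with the coset $Wg$. The action $Wg\mapsto Wg\gamma^{-1}$ becomes
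\[
g\mapsto(w_\gamma gw_\gamma^{-1})\,k_\gamma^{-1},
\]
so $G$ acts on $A[\hat\Gamma_\XX]$ by symmetries. By Theorem \ref{fixed} it fixes some $g$. This means that $gGg^{-1}\subseteq W$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corD}]
Let $e$ be the least common multiple of the orders of the finite groups $W_T$. By Theorem \ref{thmC} and Lemma \ref{average}, an element $g$ has finite order if and only if $g^e=1$. Theorem \ref{thmA} decides this. In that case $g$ is conjugate to an element of $W$, hence to $\pi(g)$. So two elements of finite order are conjugate if and only if their images under $\pi$ are conjugate in $W$.

If $g$ has finite order and length at most $n$, Lemma \ref{average} gives an element of length at most $e^2n$ that conjugates $\pi(g)$ into the union of the finite groups $W_T$. We find it by exhaustive search. This union is finite, so conjugacy in $W$ between its elements is a finite table that depends only on $\Gamma$.
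\end{proof}

\end{document}
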